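\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\title[Trivial canonical bundle and arbitrary fundamental group]{Complex threefolds with trivial canonical bundle and arbitrary fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\ol}{\overline}
\newcommand{\CC}{\mathbf C}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\SL}{\mathrm{SL}(2,\mathbf C)}
\newcommand{\eps}{\varepsilon}
\newcommand{\ptl}{\partial}
\newcommand{\dbar}{\ol{\partial}}
\newcommand{\ddb}{i\partial\ol{\partial}}
\newcommand{\proofend}{\hfill$\square$}
\newcommand{\vsp}{\vspace{3mm}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}

\begin{document}

\begin{abstract}
We study $\CC^*$-equivariant deformations of compact quotients of $\SL$, and compute the weights of the torus acting near a closed $\CC^*$-orbit.
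The weights show that, after the deformation, the orbit can be replaced by a Hopf surface without creating a zero of the holomorphic volume form.
It follows that every finitely presented group is the fundamental group of a compact complex threefold with holomorphically trivial canonical bundle.
We also determine which of these threefolds carry a balanced metric, and obtain balanced examples for every such group in every dimension $n\ge 3$.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{Ta92} C.~H.~Taubes proved that any closed oriented 4-manifold carries an anti-self-dual metric after taking the connected sum with sufficiently many copies of $\ol{\mathbf{CP}}{}^2$.
Passing to twistor spaces, he concluded that every finitely presented group is the fundamental group of a compact complex threefold.
Another proof, by twistor spaces of hyperbolic orbifolds, was given by Panov and Petrunin \cite{PP12}.
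The twistor space of an anti-self-dual manifold is balanced \cite{Mi82}; here a complex $n$-fold is called \emph{balanced} if it has a Hermitian form whose $(n-1)$-st power is closed.
But it is swept out by rational curves, and no positive power of its canonical bundle has a non-zero section.

Much less is known when the canonical bundle is required to be holomorphically trivial.
For a compact K\"ahler manifold this condition makes the fundamental group virtually abelian \cite{Be83}, and for a compact complex surface it makes the group nilpotent, by Kodaira's classification.
In dimension three there are many non-K\"ahler examples.
Among them are the conifold transitions of Clemens and Friedman \cite{Fr91}, which are balanced \cite{FLY12}, the simply connected examples with large $b_2$ of Hashimoto and Sano \cite{HS23}, and the quotients of complex Lie groups.
The work closest to ours is that of Fine and Panov.
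In \cite{FP10} they took crepant resolutions of orbifold quotients of $\SL$; the fundamental groups arising there come from 3-dimensional topology.
In \cite{FP13} they realized every finitely presented group by a \emph{symplectic} 6-manifold with $c_1=0$.
As far as we know, the holomorphic counterpart of this theorem has remained open, even if the dimension is allowed to depend on the group.

The purpose of this paper is to prove it.
We show that {\em every finitely presented group is the fundamental group of a compact complex threefold whose canonical bundle is holomorphically trivial.}
Moreover {\em the threefold can be taken to be balanced, and the same holds in every dimension $n\ge3$} (Theorem \ref{thm-main}).
By the result on surfaces just recalled, the bound on $n$ is optimal.

Our method bears some resemblance to Honda's study of LeBrun twistor spaces with torus action \cite{Ho07}.
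There one starts from a very symmetric threefold, deforms it keeping only a circle of symmetries, and reads off from the weights of a torus action which circle subgroups give something new.
They turn out to be isotropy groups of invariant curves.
We start from the homogeneous threefold $\Gamma\backslash\SL$, where $\Gamma$ is a lattice mapping onto the given group, and deform it keeping only a subgroup $\CC^*$ of $\SL$.
The closed geodesics of the hyperbolic 3-manifold give closed $\CC^*$-orbits, which are elliptic curves, and a torus acts near each of them.
Certain circle subgroups of this torus can be made into the isotropy group of a divisor which replaces the curve.
This kills the geodesic in the fundamental group, and the weights of the circle give the order of the volume form along the divisor.
On the homogeneous threefold the order is always positive.
After the deformation there is a circle for which it is zero.

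Several ingredients are taken from elsewhere.
The deformations belong to the family found by Ghys \cite{Gh95}.
The replacement of an elliptic curve by a Hopf surface is a relative of Kodaira's logarithmic transformation, and surgeries of this kind were used by Tsuji \cite{Ts84} to construct complex structures on $S^3\times S^3$.
(Logarithmic transformations also control the fundamental group in the recent complex structures on $S^6$; see \cite{En26}.)
The positivity \eqref{eqn-pos} below is well known for $\SL$; see for instance \cite{FY15}.
The passage to dimension four uses the torus bundles of Calabi and Eckmann \cite{CE53} with the metrics of Goldstein and Prokushkin \cite{GP04}.

\section{Computation of the torus action near an elliptic curve}
\noindent
\textbf{(2.1)}
We write $e(s)=\exp(2\pi i s)$ and $D(t)=\mathrm{diag}(t,t^{-1})\in\SL$.
Fix a torsion-free cocompact lattice $\Gamma\subset\SL$ and a homomorphism $\chi:\Gamma\to\ZZ$.
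They will be specified in (3.3).
For a real number $0\le\eps<1$ let $\Gamma$ act on $\SL$ by
\begin{equation}\label{eqn-action}
\gamma*g=\gamma\, g\, D\bigl(e(-\eps\chi(\gamma)/2)\bigr).
\end{equation}
The last factor lies in $\mathrm{SU}(2)$, so \eqref{eqn-action} covers the usual action of $\Gamma$ on the hyperbolic space $\SL/\mathrm{SU}(2)$.
Hence it is free, properly discontinuous and cocompact.
The quotient $X_\eps$ is a compact complex threefold, and $\pi_1(X_\eps)\simeq\Gamma$ since $\SL$ is simply connected.
The whole group $\SL$ acts on $X_0$ by right translations.
The translations by $D(t)$ commute with \eqref{eqn-action} for every $\eps$, so $X_\eps$ is a $\CC^*$-equivariant deformation of $X_0$.
Let $\xi$ be the holomorphic vector field generating this $\CC^*$-action.

Define left invariant holomorphic 1-forms on $\SL$ by
$$
g^{-1}dg=\begin{pmatrix}\theta_0&\theta_1\\ \theta_2&-\theta_0\end{pmatrix}.
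$$
They satisfy $\theta_0(\xi)=1$, $\theta_1(\xi)=\theta_2(\xi)=0$ and
\begin{equation}\label{eqn-mc}
d\theta_0=-\theta_1\wedge\theta_2,\quad
d\theta_1=-2\theta_0\wedge\theta_1,\quad
d\theta_2=2\theta_0\wedge\theta_2.
\end{equation}
The right translation by $D(t)$ multiplies $\theta_0,\theta_1,\theta_2$ by $1,t^{-2},t^2$ respectively.
Therefore the forms
$$
\theta_0,\quad \Omega=\theta_0\wedge\theta_1\wedge\theta_2,\quad
\omega_j=i\,\theta_j\wedge\ol\theta_j,\quad \omega=\omega_0+\omega_1+\omega_2
$$
descend to $X_\eps$.
In particular $\Omega$ trivializes the canonical bundle.

A real $(2,2)$-form $\Psi$ on a threefold is called positive, written $\Psi>0$, if $\Psi\wedge i\beta\wedge\ol\beta>0$ for every non-zero $(1,0)$-covector $\beta$.
We define $\Psi\ge0$ in the same way.
Every positive $(2,2)$-form is the square of a unique Hermitian form \cite{Mi82}, so a threefold is balanced exactly when it has a closed positive $(2,2)$-form.
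From \eqref{eqn-mc} we get
\begin{equation}\label{eqn-pos}
\ddb\omega=\sum_{j=0}^2 d\theta_j\wedge d\ol\theta_j
=\omega_1\wedge\omega_2+4\,\omega_0\wedge\omega_1+4\,\omega_0\wedge\omega_2>0 .
\end{equation}

\vsp\noindent
\textbf{(2.2)}
We next describe the closed orbits that will be used.
By a \emph{marking} we mean a pair $(\gamma,B)\in\Gamma\times\CC$ such that $\chi(\gamma)=\pm1$ and
$$
\lambda:=e\bigl(B+\eps\chi(\gamma)/2\bigr)
$$
is an eigenvalue of $\gamma$.
Every non-trivial element of $\Gamma$ is loxodromic, so $|\lambda|\neq1$ and $B\notin\RR$.
Choose $h\in\SL$ with $h^{-1}\gamma h=D(\lambda)$.
The coset $hD(\CC^*)$ depends only on $\gamma$ and $\lambda$.
We denote its image in $X_\eps$, which is a $\CC^*$-orbit, by $E(\gamma,B)$.

The action \eqref{eqn-action} permutes the cosets of $D(\CC^*)$ by left translation.
So the stabilizer of $hD(\CC^*)$ is $\Gamma\cap hD(\CC^*)h^{-1}$.
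This is isomorphic to a non-trivial torsion-free discrete subgroup of $\CC^*$, hence is infinite cyclic.
It is generated by $\gamma$, because $\chi(\gamma)=\pm1$ prevents $\gamma$ from being a proper power.
We shall need the following two remarks.
\begin{itemize}
\item[(a)] If $(\gamma,B)$ is a marking, so are $(\gamma,B\pm1)$ and $(\gamma^{-1},-B)$, and they give the same orbit.
\item[(b)] If two markings with $\chi(\gamma)=\chi(\gamma')=1$ give orbits which meet, then $\gamma$ and $\gamma'$ are conjugate in $\Gamma$, and $\lambda=\lambda'$.
\end{itemize}
The first is clear.
In the second, $h'\in\delta hD(\CC^*)$ for some $\delta\in\Gamma$.
Then $\gamma'$ and $\delta\gamma\delta^{-1}$ generate the same cyclic group and have the same value of $\chi$.
So they are equal, and $D(\lambda')=h'^{-1}\gamma'h'=D(\lambda)$.

Introduce coordinates $(x,y,w)\in\CC^2\times\CC^*$ on an open neighborhood of $hD(\CC^*)$ by
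$$
g=h\,D(w)\begin{pmatrix}1&x\\ y&1+xy\end{pmatrix}.
$$
Computing $g^{-1}dg$, we find
\begin{gather}
\theta_0=(1+2xy)\frac{dw}{w}-x\,dy,\label{eqn-theta}\\
\theta_1=2x(1+xy)\frac{dw}{w}+dx-x^2dy,\qquad
\theta_2=-2y\frac{dw}{w}+dy,\notag
\end{gather}
and therefore
\begin{equation}\label{eqn-vol}
\Omega=\frac{dw}{w}\wedge dx\wedge dy,\qquad
\xi=w\frac{\ptl}{\ptl w}-2x\frac{\ptl}{\ptl x}+2y\frac{\ptl}{\ptl y}.
\end{equation}
By \eqref{eqn-action} the element $\gamma$ acts in these coordinates as
\begin{equation}\label{eqn-tau}
\tau:(x,y,w)\longmapsto\bigl(e(\eps\chi(\gamma))\,x,\;e(-\eps\chi(\gamma))\,y,\;e(B)\,w\bigr).
\end{equation}
Put $V=(\CC^2\times\CC^*)/\langle\tau\rangle$, and let $E\subset V$ be the elliptic curve $\{x=y=0\}$.
The natural map $V\to X_\eps$ is a local biholomorphism, and it is injective on $E$ by the description of the stabilizer.
As $E$ is compact, the map is injective near $E$.
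In this way we identify a neighborhood of $E(\gamma,B)$ in $X_\eps$ with a neighborhood of $E$ in $V$.

\vsp\noindent
\textbf{(2.3)}
The group $(\CC^*)^3/\langle\tau\rangle$ acts on $V$ by multiplication of the coordinates.
Its maximal compact subgroup is a real 4-torus.
If $\alpha_1,\alpha_2$ are real numbers with
\begin{equation}\label{eqn-cong}
\alpha_1\equiv\eps\chi(\gamma),\qquad \alpha_2\equiv-\eps\chi(\gamma)\pmod{\ZZ},
\end{equation}
then by \eqref{eqn-tau} the transformations
\begin{equation}\label{eqn-circle}
(x,y,w)\longmapsto\bigl(e(\alpha_1s)\,x,\;e(\alpha_2s)\,y,\;e(Bs)\,w\bigr),\qquad s\in\RR/\ZZ,
\end{equation}
form a circle subgroup of this torus.
An orbit of the circle lifts to a path from a point to its image under $\tau$, so it represents the conjugacy class of $\gamma$ in $\pi_1(X_\eps)$.
When both weights are positive, these orbits can be shrunk to the points of a divisor.

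\begin{prop}\label{prop-local}
Let $\alpha_1,\alpha_2>0$ satisfy \eqref{eqn-cong}.
Then there are a complex threefold $V'$, a Hopf surface $H\subset V'$ and a biholomorphism $V'\setminus H\simeq V\setminus E$ with the following properties.
\begin{itemize}
\item[(i)] The function $\rho=|x|^{1/\alpha_1}+|y|^{1/\alpha_2}$ extends to a proper continuous function on each of $V$ and $V'$, with zero set $E$ and $H$ respectively.
\item[(ii)] The circle \eqref{eqn-circle} acts on $V'$ fixing $H$ pointwise, and its orbits near $H$ are meridians of $H$.
\item[(iii)] The vector field $\xi$ extends holomorphically to $V'$ and is tangent to $H$. If $z_0$ is a local defining function of $H$, then $\theta_0-B\,dz_0/z_0$ extends holomorphically across $H$.
\item[(iv)] The form $\Omega$ extends holomorphically to $V'$, and its order along $H$ is $\alpha_1+\alpha_2-1$.
\end{itemize}
The weights can be chosen so that this order is zero if and only if $\eps\neq0$.
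\end{prop}

\noindent Proof.
Consider the automorphism
$$
\kappa:(z_0,z_1,z_2)\longmapsto\bigl(e(-1/B)\,z_0,\;e(\alpha_1/B)\,z_1,\;e(\alpha_2/B)\,z_2\bigr)
$$
of $\CC\times(\CC^2\setminus\{0\})$.
Put $\mu=|e(1/B)|$, which differs from $1$ since $B\notin\RR$.
The positive function $\nu=|z_1|^{1/\alpha_1}+|z_2|^{1/\alpha_2}$ satisfies $\nu\circ\kappa=\mu\nu$.
Hence $\kappa$ generates a free and properly discontinuous action.
Let $V'$ be the quotient and $H$ the image of $\{z_0=0\}$, which is a primary Hopf surface.

On the space $\CC\times(\CC^2\setminus\{0\})$ with coordinates $(s,z_1,z_2)$ we set
\begin{equation}\label{eqn-change}
z_0=e(s),\qquad x=e(\alpha_1s)\,z_1,\quad y=e(\alpha_2s)\,z_2,\quad w=e(Bs),
\end{equation}
and consider the two commuting automorphisms
\begin{align*}
\sigma_1(s,z_1,z_2)&=(s+1,\,z_1,\,z_2),\\
\sigma_2(s,z_1,z_2)&=\bigl(s-1/B,\;e(\alpha_1/B)\,z_1,\;e(\alpha_2/B)\,z_2\bigr).
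\end{align*}
The map $(z_0,z_1,z_2)$ identifies the quotient by $\sigma_1$ with $\CC^*\times(\CC^2\setminus\{0\})$, and $\sigma_2$ induces $\kappa$ on it.
The functions $(s,x,y)$ are also global coordinates, and in them $\sigma_2$ only translates $s$ by $-1/B$.
So the map $(x,y,w)$ identifies the quotient by $\sigma_2$ with $(\CC^2\setminus\{0\})\times\CC^*$, and by \eqref{eqn-cong} $\sigma_1$ induces $\tau$ on it.
Thus $V'\setminus H$ and $V\setminus E$ are both the quotient by $\langle\sigma_1,\sigma_2\rangle$.
This is the required biholomorphism.

Statement (i) is clear for $V$.
Since the $\alpha_j$ are real, \eqref{eqn-change} gives $\rho=|z_0|\,\nu$.
Every $\kappa$-orbit meets the set $\{1\le\nu\le\max(\mu,\mu^{-1})\}$, on which $|z_0|\,\nu$ is proper.
This proves (i) for $V'$.
The circle \eqref{eqn-circle} rotates $z_0$ and fixes $z_1,z_2$, which proves (ii).

Put $d=\alpha_1+\alpha_2$. This is a positive integer by \eqref{eqn-cong}.
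From \eqref{eqn-change} we obtain
$$
\frac{dw}{w}=B\frac{dz_0}{z_0},\qquad xy=z_0^{d}z_1z_2,\qquad
x\,dy=z_0^{d}z_1\,dz_2+\alpha_2z_0^{d-1}z_1z_2\,dz_0 .
$$
Together with \eqref{eqn-theta} this gives the assertion on $\theta_0$.
Further \eqref{eqn-vol} becomes
\begin{gather*}
\Omega=B\,z_0^{d-1}\,dz_0\wedge dz_1\wedge dz_2,\\
\xi=\frac1B\,z_0\frac{\ptl}{\ptl z_0}-\Bigl(2+\frac{\alpha_1}{B}\Bigr)z_1\frac{\ptl}{\ptl z_1}
+\Bigl(2-\frac{\alpha_2}{B}\Bigr)z_2\frac{\ptl}{\ptl z_2}.
\end{gather*}
So (iii) and (iv) hold.

If $\eps=0$, both weights are positive integers and $d\ge2$.
If $0<\eps<1$, we get $d=1$ by taking $(\alpha_1,\alpha_2)=(\eps,1-\eps)$ when $\chi(\gamma)=1$, and $(\alpha_1,\alpha_2)=(1-\eps,\eps)$ when $\chi(\gamma)=-1$.
\proofend

\section{Equivariant modifications of the threefold and examples}
\noindent
\textbf{(3.1)}
From now on we fix $0<\eps<1$ and always use the weights with $\alpha_1+\alpha_2=1$.
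Let $(\gamma_j,B_j)$, $1\le j\le k$, be markings whose curves $E_j=E(\gamma_j,B_j)$ are pairwise disjoint.
For small $r>0$ the sets $\{\rho<r\}$ give disjoint neighborhoods of these curves in $X_\eps$.
We replace each of them by the corresponding subset $\{\rho<r\}$ of $V'$.
By Proposition \ref{prop-local} (i) the result is a compact Hausdorff complex threefold $X$.
We call it the \emph{modification of $X_\eps$ along the markings}, although it is not bimeromorphic to $X_\eps$.
It contains disjoint Hopf surfaces $H_1,\dots,H_k$.
Writing now $E=\bigcup E_j$ and $H=\bigcup H_j$, we have
$$
X\setminus H=X_\eps\setminus E,
$$
and punctured neighborhoods of $H$ correspond to punctured neighborhoods of $E$.

\begin{prop}\label{prop-top}
The threefold $X$ has holomorphically trivial canonical bundle, and the $\CC^*$-action on $X\setminus H$ extends to $X$.
The group $\pi_1(X)$ is the quotient of $\Gamma$ by the normal closure of $\gamma_1,\dots,\gamma_k$, and $b_2(X)\ge k-b_1(\Gamma)$.
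\end{prop}

\noindent Proof.
By Proposition \ref{prop-local} (iv), $\Omega$ extends to a nowhere vanishing holomorphic 3-form on $X$.
By (iii), $\xi$ extends to a holomorphic vector field tangent to $H$.
Its flow is periodic on $X\setminus H$, hence on $X$.

Since $E$ has real codimension four, $\pi_1(X\setminus H)=\pi_1(X_\eps\setminus E)=\Gamma$.
By van Kampen's theorem, putting back a connected smooth divisor divides the fundamental group by the normal closure of its meridian.
The meridian of $H_j$ represents $\gamma_j$ by (ii), so $\pi_1(X)$ is as stated.
Finally, the homology sequence of the pair $(X,X\setminus H)$ and the Thom isomorphism give an exact sequence
\begin{equation}\label{eqn-seq}
H_2(X,\RR)\longrightarrow\RR^k\longrightarrow H_1(\Gamma,\RR).
\end{equation}
The first map takes the intersection numbers with the $H_j$, and the second sends the $j$-th basis vector to $[\gamma_j]$.
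The bound on $b_2(X)$ follows.
\proofend

\vsp\noindent
\textbf{(3.2)}
In this subsection we decide when $X$ is balanced.
The form \eqref{eqn-pos} need not extend across $H$, so we first cut it off near $E$.

\begin{lemma}\label{lem-cut}
For every neighborhood $U$ of $E$ in $X_\eps$ there is a smooth real function $f$ on $X_\eps$, vanishing near $E$, such that $\ddb(f\omega)\ge0$ everywhere and $\ddb(f\omega)>0$ outside $U$.
\end{lemma}

\noindent Proof.
By \eqref{eqn-tau} the function $R=|x|^2+|y|^2$ is well defined near each $E_j$.
Put $\ell=-\log R$, and choose a smooth real function $\psi$ on $X_\eps\setminus E$ equal to $-\log\ell$ near $E$.
Since $\log R$ is plurisubharmonic and $\ell\ge1$ near $E$, we have there
$$
\ddb\psi=\frac{\ddb\log R}{\ell}+\frac{i\,\ptl\log R\wedge\dbar\log R}{\ell^2}
\ \ge\ \frac{\ddb R}{R\,\ell^2},
\qquad |d\psi|=O\Bigl(\frac1{\sqrt R\,\ell}\Bigr).
$$
The form $\ddb R$ is semi-positive of rank two, so $\ddb R\wedge\omega>0$.
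Hence the real $(2,2)$-form
$$
P=\ddb\psi\wedge\omega+i\,\ptl\psi\wedge\dbar\omega-i\,\dbar\psi\wedge\ptl\omega
$$
satisfies, for some constants $C_1,C_2>0$,
$$
P\ \ge\ \Bigl(\frac{C_1}{R\,\ell^2}-\frac{C_2}{\sqrt R\,\ell}\Bigr)\,\omega^2
$$
near $E$.
As one approaches $E$, $\sqrt R\,\ell$ tends to $0$ and $\psi$ tends to $-\infty$.
So we can choose $t_0$ such that the set $\{\psi<t_0\}$ is contained in $U$ and $P>0$ on it.
The set $\{\psi\ge t_0\}$ is compact, and by \eqref{eqn-pos} there is $C_0>0$ with $P+C_0\,\ddb\omega>0$ on this set.

Take a smooth, convex, non-decreasing function $F:\RR\to[0,\infty)$ which vanishes near $-\infty$ and equals $t-t_0+C_0$ for $t\ge t_0$.
Put $f=F(\psi)$, extended by zero over $E$.
Then
$$
\ddb(f\omega)=F''(\psi)\,i\,\ptl\psi\wedge\dbar\psi\wedge\omega+F'(\psi)\,P+F(\psi)\,\ddb\omega .
$$
On $\{\psi<t_0\}$ each of the three terms is $\ge0$.
On $\{\psi\ge t_0\}$ the sum is at least $P+C_0\,\ddb\omega>0$.
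\proofend

\vsp
Since $f$ vanishes near $E$, we may regard $\ddb(f\omega)$ as an exact form on $X$.
Its integral over any prime divisor of $X$ is zero, so the divisor cannot meet the set where the form is positive.
As $U$ is arbitrary, $H_1,\dots,H_k$ are the only prime divisors of $X$.
In particular $X$ has no non-constant meromorphic function.

We shall use the duality between Bott--Chern and Aeppli cohomology \cite[Chapter 2]{An14}.
For a compact complex $n$-fold, put
$$
H_{BC}^{p,q}=\frac{\ker\ptl\cap\ker\dbar}{\mathrm{im}\,\ptl\dbar},\qquad
H_A^{p,q}=\frac{\ker\ptl\dbar}{\mathrm{im}\,\ptl+\mathrm{im}\,\dbar},
$$
computed with smooth $(p,q)$-forms.
The duality says that integration of the wedge product is a perfect pairing $H_{BC}^{p,q}\times H_A^{n-p,n-q}\to\CC$.
On a connected manifold $H_A^{0,0}=\CC$ by the maximum principle, so an $(n,n)$-form with integral zero is $\ptl\dbar$-exact.

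\begin{prop}\label{prop-bal}
Let $m_1,\dots,m_k$ be positive real numbers.
There is a closed positive $(2,2)$-form $\Psi$ on $X$ with $\int_{H_j}\Psi=m_j$ for all $j$ if and only if
\begin{equation}\label{eqn-bal}
\sum_{j=1}^k m_j[\gamma_j]=0\ \text{ in } H_1(\Gamma,\RR)\qquad\text{and}\qquad\sum_{j=1}^k m_jB_j=0 .
\end{equation}
In particular $X$ is balanced if and only if \eqref{eqn-bal} has a positive solution.
\end{prop}

\noindent Proof.
Suppose that $\Psi$ exists.
Applying \eqref{eqn-seq} to the Poincar\'e dual of $[\Psi]$ we get the first equation.
On $X\setminus H$ we have $d(\theta_0\wedge\Psi)=d\theta_0\wedge\Psi=0$ for reasons of type.
Apply Stokes' theorem on the complement of a tubular neighborhood of $H$, and let its radius tend to zero.
By Proposition \ref{prop-local} (iii) the result is $2\pi i\sum m_jB_j=0$.

Conversely, assume \eqref{eqn-bal}.
We construct $\Psi$ in three steps.

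\smallskip
\emph{Step 1. There is a closed real $(2,2)$-form $\Psi_0$ on $X$ with $\int_{H_j}\Psi_0=m_j$ for all $j$.}
The vectors $(\int_{H_j}\Phi)_j$, where $\Phi$ runs over the closed real $(2,2)$-forms, make up a linear subspace of $\RR^k$.
Let $(a_1,\dots,a_k)$ be orthogonal to this subspace.
It suffices to show $\sum m_ja_j=0$.

Choose defining sections $\zeta_j$ of the $H_j$ and Hermitian metrics on the bundles $\mathscr O(H_j)$, and let $\varphi$ be the average of $\sum a_j\log|\zeta_j|^2$ over $U(1)\subset\CC^*$.
Then $\varphi-a_j\log|z_0|^2$ is smooth across $H_j$ for any local defining function $z_0$.
By the Poincar\'e--Lelong formula, $\Theta=-\frac{1}{2\pi}\ddb\varphi$ extends to a smooth closed real $(1,1)$-form on $X$ representing $\sum a_j[H_j]$.
By the choice of the $a_j$, it pairs to zero with every closed $(2,2)$-form.
So its Aeppli class vanishes, and since $\Theta$ is real we can write
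$$
\Theta=\dbar S+\ptl\ol S
$$
with a smooth $(1,0)$-form $S$ on $X$.
After averaging, $S$ is $U(1)$-invariant.

From $\ptl\Theta=0$ we see that $\ptl S$ is a closed holomorphic 2-form.
By Hartogs' theorem its restriction to $X_\eps\setminus E$ extends to a closed $U(1)$-invariant holomorphic 2-form on $X_\eps$.
Let $\beta$ be the contraction of this form with $\xi$.
It is a holomorphic 1-form on $X_\eps$, and it is closed by Cartan's formula.
Hence $\int_{X_\eps}i\beta\wedge\ol\beta\wedge\ddb\omega=0$, and \eqref{eqn-pos} forces $\beta=0$.
So the 2-form is a multiple of $\theta_1\wedge\theta_2=-d\theta_0$ by a holomorphic function on $X_\eps$.
Thus $\ptl S=c\,d\theta_0$ on $X\setminus H$ for a constant $c\in\CC$.

On $X\setminus H$ we now have
$$
d(S+\ol S)=\Theta+c\,d\theta_0+\ol c\,d\ol\theta_0,\qquad
\Theta=\frac{i}{4\pi}\,d(\ptl\varphi-\dbar\varphi).
$$
Therefore the real 1-form
$$
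\eta=S+\ol S-c\,\theta_0-\ol c\,\ol\theta_0-\frac{i}{4\pi}(\ptl\varphi-\dbar\varphi)
$$
is closed, and defines a class in $H^1(X\setminus H,\RR)=H^1(\Gamma,\RR)$.
Integrate it over a meridian of $H_j$ and let the meridian shrink.
The smooth form $S+\ol S$ contributes nothing in the limit, and Proposition \ref{prop-local} (iii) gives
$$
\langle[\eta],[\gamma_j]\rangle=a_j-2\,\mathrm{Re}\,(2\pi i\,c\,B_j).
$$
Multiplying by $m_j$, summing over $j$ and using \eqref{eqn-bal}, we obtain $\sum m_ja_j=0$.

\smallskip
\emph{Step 2. The form can be made positive near $H$.}
Choose a positive volume form on $H_j$ with integral $m_j$.
It equals $\Psi_0|_{H_j}+\ddb\lambda_j$ for some real $(1,1)$-form $\lambda_j$ on $H_j$.
Take a real $(1,1)$-form $\Lambda$ on $X$ whose pull-back to each $H_j$ is $\lambda_j$, and put $\Psi_1=\Psi_0+\ddb\Lambda$.
At a point of $H$, the Hermitian form $\beta\mapsto\Psi_1\wedge i\beta\wedge\ol\beta$ is then positive on the conormal line $\CC\,dz_0$.

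Let $\omega'$ be any Hermitian form on $X$ and put $u=\prod|\zeta_j|^2$.
At a point of $H$, the form $\ddb(u\,\omega')$ is a positive multiple of $i\,dz_0\wedge d\ol z_0\wedge\omega'$.
The associated Hermitian form on covectors is semi-positive, and its kernel is exactly the conormal line.
Since $H$ is compact, for large $C$ the form
$$
\Psi_2=\Psi_1+C\,\ddb(u\,\omega')
$$
is positive at every point of $H$, and hence on an open neighborhood $U'$ of $H$.

\smallskip
\emph{Step 3. The form can be made positive everywhere.}
Apply Lemma \ref{lem-cut} to $U=(U'\setminus H)\cup E$ and put $\Psi=\Psi_2+C'\,\ddb(f\omega)$.
This is positive on $U'$ for every $C'\ge0$, and on the compact set $X\setminus U'$ for large $C'$.
It differs from $\Psi_0$ by an exact form, so it is closed and has the required integrals.
\proofend

\vsp\noindent
\textbf{(3.3)}
It remains to choose the lattice and the markings.

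\begin{thm}\label{thm-main}
Let $G$ be a finitely presented group and $n\ge3$.
Then there is a compact connected balanced complex manifold of dimension $n$ whose canonical bundle is holomorphically trivial and whose fundamental group is isomorphic to $G$.
For $n=3$ there are such manifolds with arbitrarily large second Betti number, all admitting a non-trivial $\CC^*$-action and having algebraic dimension zero.
\end{thm}

\noindent Proof.
We begin by recalling a standard source of lattices with free quotients.
Let $W$ be the reflection group of the compact right-angled hyperbolic dodecahedron.
It is generated by one involution for each face, with the relations that adjacent faces commute.
Keeping three pairwise non-adjacent faces and sending the other generators to $1$, we get a surjection $W\to\ZZ/2*\ZZ/2*\ZZ/2$.
The target has a free subgroup of rank two and index two.
Take the inverse image in $\SL$ of the orientation preserving subgroup of $W$.
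By Selberg's lemma it has a torsion-free subgroup $\Gamma_0$ of finite index.
The image of $\Gamma_0$ in $\ZZ/2*\ZZ/2*\ZZ/2$ has finite index, so it contains free subgroups of finite index and arbitrarily large rank.
Their inverse images in $\Gamma_0$ are torsion-free cocompact lattices.
Hence we can find such a lattice $\Gamma$ with a surjection
$$
(p,\chi,\chi'):\Gamma\longrightarrow G\times\ZZ\times\ZZ .
$$
We use this $\Gamma$ and $\chi$ to define $X_\eps$.

Since $\Gamma$ is finitely generated and $G$ is finitely presented, $N=\ker p$ is the normal closure of finitely many elements.
The set $N_1=\{\delta\in N\,|\,\chi(\delta)=1\}$ is non-empty, and it generates $N$.
Indeed, for $\gamma\in N$ and $\delta\in N_1$ we have $\gamma\delta^{1-\chi(\gamma)}\in N_1$.
Moreover $N_1$ contains infinitely many conjugacy classes of $\Gamma$, because $\chi'$ takes every value on it.
So for every sufficiently large $l\ge 3$ there are pairwise non-conjugate elements $\delta_1,\dots,\delta_l\in N_1$ such that $N$ is already the normal closure of $\delta_3,\dots,\delta_l$.

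For each $j$ choose markings $(\delta_j,b_j)$ and $(\delta_j,b'_j)$ belonging to the two different eigenvalues of $\delta_j$.
By (b) in (2.2) the resulting $2l$ curves are pairwise disjoint.
The number $Z_j=b_j-b'_j$ is not real, because $\mathrm{Im}\,b'_j=-\mathrm{Im}\,b_j\neq0$.
By (a) we may add integers to $b_2$ and $b_3$, and so arrange that any two of $Z_1,Z_2,Z_3$ are linearly independent over $\RR$.
Take $c_3=1$ and sufficiently small non-zero real numbers $c_4,\dots,c_l$, and determine $c_1,c_2\in\RR$ by
\begin{equation}\label{eqn-rel}
\sum_{j=1}^l c_jZ_j=0 .
\end{equation}
Then all the $c_j$ are non-zero.
Let $s_j=\pm1$ be the sign of $c_j$, and let $X$ be the modification of $X_\eps$ along the $2l$ markings
$$
(\delta_j^{\,s_j},\;s_jb_j),\qquad(\delta_j^{-s_j},\;-s_jb'_j),\qquad 1\le j\le l .
$$
By (a) their curves are the $2l$ curves above.
Denote the corresponding Hopf surfaces by $H_j$ and $H'_j$.
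By Proposition \ref{prop-top}, $X$ has trivial canonical bundle and a $\CC^*$-action, $\pi_1(X)\simeq\Gamma/N\simeq G$, and $b_2(X)\ge2l-b_1(\Gamma)$.
Its algebraic dimension is zero, as we saw after Lemma \ref{lem-cut}.
Give both markings of index $j$ the coefficient $|c_j|$.
Then the first sum in \eqref{eqn-bal} cancels in pairs, and the second vanishes by \eqref{eqn-rel}.
So by Proposition \ref{prop-bal} there is a Hermitian form $\omega_X$ on $X$ with
\begin{equation}\label{eqn-equal}
d(\omega_X^2)=0,\qquad\int_{H_j}\omega_X^2=\int_{H'_j}\omega_X^2\quad(1\le j\le l).
\end{equation}
This proves the theorem for $n=3$.

For $n=4$ we use the line bundles $L_j=\mathscr O(H_j-H'_j)$, $j=1,2$.
Since $\omega_X^2$ is closed, the elliptic operator $v\mapsto(\ddb v\wedge\omega_X^2)/\omega_X^3$ on functions is self-adjoint.
Its kernel consists of the constants, so its image consists of the functions with mean zero.
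Hence by \eqref{eqn-equal} each $L_j$ has a Hermitian metric whose curvature form $F_j$ satisfies $F_j\wedge\omega_X^2=0$.
Let $L_j^\times$ be the complement of the zero section, and let $Y$ be the quotient of $L_1^\times\times_XL_2^\times$ by the $\CC$-action $(v_1,v_2)\mapsto(\exp(t)v_1,\exp(it)v_2)$.
Each orbit meets $\{|v_1|=|v_2|=1\}$ exactly once.
So $Y\to X$ is a holomorphic principal bundle whose fiber is an elliptic curve, and it is diffeomorphic to the fiber product of the unit circle bundles of $L_1$ and $L_2$.
Its vertical tangent bundle is holomorphically trivial, hence so is the canonical bundle of $Y$.

The $(1,0)$-form $\vartheta=i\,\ptl\log|v_1|^2-\ptl\log|v_2|^2$ is invariant under the $\CC$-action and vanishes on its orbits.
So it descends to $Y$, where it is non-zero on the fibers.
Its differential is a linear combination of $F_1$ and $F_2$ with constant coefficients.
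Therefore $\omega_Y=\omega_X+i\,\vartheta\wedge\ol\vartheta$ is a Hermitian form on $Y$, and
$$
\omega_Y^3=\omega_X^3+3\,\omega_X^2\wedge i\,\vartheta\wedge\ol\vartheta
$$
is closed.

In the exact sequence $\pi_2(X)\to\ZZ^2\to\pi_1(Y)\to\pi_1(X)\to1$, the first map is given, up to sign, by the intersection numbers with $H_1-H'_1$ and $H_2-H'_2$.
As in Proposition \ref{prop-top}, the fundamental group of $X\setminus(H_1\cup H'_1\cup H_2\cup H'_2)$ is the quotient of $\Gamma$ by the normal closure of $\delta_3,\dots,\delta_l$, that is, $\Gamma/N$.
So the meridians of $H_1$ and $H_2$ are null-homotopic in this complement.
Adding small normal discs to the null-homotopies, we get spheres whose intersection numbers with the two divisors are $(1,0)$ and $(0,1)$.
Thus the first map is surjective and $\pi_1(Y)\simeq G$.

For $n\ge5$ take the product of $X$ with a smooth hypersurface of degree $n-1$ in $\mathbf{CP}^{n-2}$.
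The hypersurface is K\"ahler, simply connected and has trivial canonical bundle, and a product of balanced metrics is balanced.
\proofend

\vsp\noindent
\textbf{(3.4)}
We close with some special cases of the construction and of the theorem.

\begin{example}
Let $\eps=1/2$, so that $\alpha_1=\alpha_2=1/2$.
Then $X_\eps$ has the homogeneous threefold $\chi^{-1}(4\ZZ)\backslash\SL$ as a finite unramified cover.
The automorphism $\kappa$ has the form $(z_0,z_1,z_2)\mapsto(q^{-2}z_0,qz_1,qz_2)$.
Hence $V'$ is a principal elliptic bundle over the total space of $\mathscr O(-2)\to\mathbf{CP}^1$, and $H$ is the Hopf fibration over the zero section.
In this case the modification combines the crepant resolution of $\CC^2/\pm1$ with a logarithmic transformation.
A resolution alone, as in \cite{FP10}, can kill only the subgroup generated by elements with fixed points, whereas the $\gamma_j$ have infinite order.
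\end{example}

\begin{example}
In the proof of Theorem \ref{thm-main}, use only the markings $(\delta_j,b_j)$.
Since $\chi(\delta_j)=1$ for all $j$, the first equation of \eqref{eqn-bal} has no positive solution.
So every finitely presented group is also the fundamental group of a compact threefold with trivial canonical bundle which admits no balanced metric.
\end{example}

\begin{example}
Let $G$ be finite and pass to the universal cover of $X$.
We find that every finite group acts freely on some simply connected compact balanced threefold, preserving a holomorphic volume form.
\end{example}

\begin{example}
Let $G$ be Higman's group \cite{Hi51}, which is infinite, finitely presented and has no non-trivial finite quotient.
Then $X$ is a balanced threefold with trivial canonical bundle and infinite fundamental group, but without any non-trivial connected finite unramified cover.
By \cite{Be83} this cannot happen for a K\"ahler manifold with trivial canonical bundle.
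\end{example}

\begin{thebibliography}{99}

\bibitem{An14} D.~Angella, \emph{Cohomological aspects in complex non-K\"ahler geometry}, Lecture Notes in Math. \textbf{2095}, Springer, 2014.

\bibitem{Be83} A.~Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18} (1983), 755--782.

\bibitem{CE53} E.~Calabi and B.~Eckmann, \emph{A class of compact, complex manifolds which are not algebraic}, Ann. of Math. \textbf{58} (1953), 494--500.

\bibitem{En26} P.~Engel, \emph{Complex structures on $S^6$}, arXiv:2609.38442.

\bibitem{FY15} T.~Fei and S.-T.~Yau, \emph{Invariant solutions to the Strominger system on complex Lie groups and their quotients}, Comm. Math. Phys. \textbf{338} (2015), 1183--1195.

\bibitem{FP10} J.~Fine and D.~Panov, \emph{Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical bundle}, Geom. Topol. \textbf{14} (2010), 1723--1763.

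\bibitem{FP13} J.~Fine and D.~Panov, \emph{The diversity of symplectic Calabi--Yau six-manifolds}, J. Topol. \textbf{6} (2013), 644--658.

\bibitem{Fr91} R.~Friedman, \emph{On threefolds with trivial canonical bundle}, Proc. Sympos. Pure Math. \textbf{53} (1991), 103--134.

\bibitem{FLY12} J.~Fu, J.~Li and S.-T.~Yau, \emph{Balanced metrics on non-K\"ahler Calabi--Yau threefolds}, J. Differential Geom. \textbf{90} (2012), 81--129.

\bibitem{Gh95} \'E.~Ghys, \emph{D\'eformations des structures complexes sur les espaces homog\`enes de $\SL$}, J. Reine Angew. Math. \textbf{468} (1995), 113--138.

\bibitem{GP04} E.~Goldstein and S.~Prokushkin, \emph{Geometric model for complex non-K\"ahler manifolds with $\mathrm{SU}(3)$ structure}, Comm. Math. Phys. \textbf{251} (2004), 65--78.

\bibitem{HS23} K.~Hashimoto and T.~Sano, \emph{Examples of non-K\"ahler Calabi--Yau 3-folds with arbitrarily large $b_2$}, Geom. Topol. \textbf{27} (2023), 131--152.

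\bibitem{Hi51} G.~Higman, \emph{A finitely generated infinite simple group}, J. London Math. Soc. \textbf{26} (1951), 61--64.

\bibitem{Ho07} N.~Honda, \emph{Equivariant deformations of LeBrun's self-dual metrics with torus action}, Proc. Amer. Math. Soc. \textbf{135} (2007), 495--505.

\bibitem{Mi82} M.~L.~Michelsohn, \emph{On the existence of special metrics in complex geometry}, Acta Math. \textbf{149} (1982), 261--295.

\bibitem{PP12} D.~Panov and A.~Petrunin, \emph{Telescopic actions}, Geom. Funct. Anal. \textbf{22} (2012), 1814--1831.

\bibitem{Ta92} C.~H.~Taubes, \emph{The existence of anti-self-dual conformal structures}, J. Differential Geom. \textbf{36} (1992), 163--253.

\bibitem{Ts84} H.~Tsuji, \emph{Complex structures on $S^3\times S^3$}, T\^ohoku Math. J. \textbf{36} (1984), 351--376.

\end{thebibliography}

\end{document}
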